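# The Spherical Model Determines Rapid Mixing of $O(N)$ Spin Systems at Large $N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known criteria for rapid mixing of the $O(N)$ model bound the spectrum or the row sums of the interaction matrix. They stop at the mean-field threshold, which is usually well short of the phase transition. We show that when $N$ is a large constant, independent of the number of spins, the correct criterion is that the propagator of the spherical model is bounded. For every interaction matrix of bounded norm, this condition is necessary and sufficient for a spectral gap under all external fields, up to an arbitrarily small change of temperature. It also gives $O(n\log n)$ mixing of Glauber dynamics. For ferromagnets on any graph it reduces to one convex program, and on $\mathbb Z^d$ its threshold matches the infrared bound. In zero field we obtain a spectral gap up to the critical temperature of the vector Sherrington–Kirkpatrick and Hopfield models, and we compute the gap of finite-range models with couplings of arbitrary sign.

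## 1 Introduction

Localization schemes give mixing bounds for spin systems that depend only on the spectrum of the interaction matrix [BB19, CE22]. Anari, Koehler and Vuong [AKV24] improved these bounds for the Ising and $O(N)$ models with a trickle-down equation, and asked whether their conditions are optimal. Behind that question is a broader one: which property of an interaction matrix decides whether the dynamics is fast?

Spectral conditions miss the phase transition in most models of interest. For Ising spins, the transition has been reached for ferromagnets by a correlation inequality [DSS23, BD24], and for the Sherrington–Kirkpatrick (SK) model by an argument specific to its disorder [OAI26]. For vector spins, the best general results we know of stop at the mean-field threshold [Hel98, Led01, LL26].

We study the $O(N)$ model with spins $x_1,\dots,x_n$ on the sphere of radius $\sqrt N$ in $\mathbb R^N$:
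$$\mu_{J,h}(dx)\propto\exp\Big(\tfrac12\sum_{i,j}J_{ij}\langle x_i,x_j\rangle+\sum_i\langle h_i,x_i\rangle\Big)\prod_i\sigma(dx_i).$$
Here $\sigma$ is the uniform measure and $J$ is symmetric with zero diagonal. The unit-spin interaction matrix of [AKV24] is $NJ$. In our scaling the mean-field condition reads $\lambda_{\max}(J)<1$.

**Our contribution.** We answer the broader question when $N$ is a large constant. The spherical model replaces each constraint $|x_i|^2=N$ by a Lagrange multiplier, and it describes the limit $N\to\infty$ [Sta68, KT71]. We prove that it governs the dynamics at fixed $N$, uniformly in $n$. Our first theorem needs no symmetry, sparsity, sign condition or randomness in $J$. Two consequences of our results follow.

**Example application: lattice ferromagnets.** Let
$$\beta_*(d)=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d\sum_{j}2(1-\cos k_j)},$$
which is infinite for $d\le2$. For $d\geq 3$, the nearest-neighbor model has long-range order at every $\beta>\beta_*(d)$ and every $N$ [FSS76].

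**Theorem 1 (Informal).** *For $\beta<\beta_*(d)$ and $N\ge N_0(\beta,d)$, Glauber dynamics on any $n$ sites of $\mathbb Z^d$ mixes in $O(n\log n)$ steps, under all boundary conditions and external fields.*

**Example application: the vector SK model.** Here the entries $J_{ij}\sim\mathcal N(0,\beta^2/n)$, $i<j$, are independent. The predicted critical point is $\beta=1$ [AJKT78].

**Theorem 2 (Informal).** *For $\beta<1$ and $N\ge N_0(\beta)$, the zero-field model has a dimension-free spectral gap with high probability. For $\beta>1$ the gap tends to zero as $n\to\infty$ and then $N\to\infty$.*

### 1.1 Our results

We write $\|\cdot\|$ for the operator norm and $C_P(\mu)$ for the Poincaré constant, which is the inverse spectral gap of Langevin dynamics. ATE stands for approximate tensorization of entropy. Set
$$\chi_N(J)=\sup_h\|\operatorname{cov}(\mu_{J,h})\|.$$

**Definition 3.** A *propagator* for $J$ is a positive definite matrix $(D-J)^{-1}$ with $D$ diagonal. The *spherical susceptibility* is
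$$\chi_\infty(J)=\sup\{\|G\|:\ G\text{ is a propagator for }J,\ G_{ii}\le1\text{ for all }i\}.$$
We write $C(J)$ for the unique propagator with unit diagonal. It maximizes $\log\det C+\operatorname{tr}(JC)$ over correlation matrices.

**A characterization under all external fields.**

**Theorem 4.** *Let $K\ge1$ and $0<\varepsilon\le1/4$. There is $N_0=e^{O(K^3)}/\varepsilon^2$ such that the following hold for all $N\ge N_0$, all $n$, and all $J$ with $\|J\|\le K$.*

1. *Suppose $\chi_\infty((1+\varepsilon)J)\le K$. Then every $\mu_{J,h}$ satisfies ATE with constant $e^{O(K^3)}$, and*
$$(1-\varepsilon)\chi_\infty((1-\varepsilon)J)-\varepsilon\ \le\ \chi_N(J)\ \le\ (1+\varepsilon)\chi_\infty((1+\varepsilon)J)+\varepsilon .$$
2. *Conversely, if $C_P(\mu_{J,h})\le K$ for every $h$, then $\chi_\infty((1-\varepsilon)J)\le2K$.*

In case 1, Glauber dynamics comes within total variation distance $\zeta$ of $\mu_{J,h}$ in $O_K(n\log(nN/\zeta))$ steps from any start. Also $C_P=O_K(1)$. Combining ATE with the single-spin inequality of [ZQM11], as in [AKV24], gives a log-Sobolev constant independent of $n$ and $h$.

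For ferromagnets the supremum in Definition 3 is explicit.

**Theorem 5.** *If $J_{ij}\ge0$ for all $i,j$, then $\chi_\infty(J)=\|C(J)\|$.*

**Mean-field interactions in zero field.** An adversarial field can remove frustration, so the zero-field threshold may lie beyond that of Theorem 4. The next criterion is deterministic. Maxima of diagonal matrices are taken entrywise.

**Theorem 6.** *For $K\ge1$ and $0<\varepsilon\le1$ there are $\eta>0$ and $N_0$ with the following property. Let $\|J\|\le K$, and let $C=(\Lambda-J)^{-1}$ be a propagator with $\|C\|,\|C^{-1}\|\le K$. Assume:*

1. *$\sum_i(C_{ii}-1)^2\le\eta n$;*
2. *$\max(\Lambda+\Delta,I)-J\succeq\varepsilon I$ for every diagonal $\Delta$ with $\sum_i\Delta_i^2\le\varepsilon n$.*

*Then $C_P(\mu_{J,0})\le2/\varepsilon$ for all $N\ge N_0$.*

For the corollary, let $\tilde J$ be an orthogonally invariant random matrix. Assume that its spectral distribution converges in probability to a compactly supported law $\varrho$ of mean zero, and that its extreme eigenvalues converge to the edges $\lambda_\pm$ of $\varrho$. Let $J$ be $\tilde J$ with the diagonal removed, and put $S(\lambda)=\int\varrho(d\theta)/(\lambda-\theta)$.

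**Corollary 7.**

1. *If $S(\lambda)=1$ for some $\lambda\in(\lambda_+,2)$, there are $K,N_0$ such that for $N\ge N_0$ we have $C_P(\mu_{J,0})\le K$ with high probability.*
2. *If $S(\lambda_+)<1$, then for every $K$ and all $N\geq N_0(K)$ we have $C_P(\mu_{J,0})>K$ with high probability.*

**Finite-range interactions in zero field.**

**Theorem 8.** *Suppose the sites carry a metric in which balls of radius $r$ have at most $K(1+r)^K$ points, and $J_{ij}=0$ at distance greater than $1$. If $\|J\|\le K$ and $\|C(J)\|\le K$, then for $N\ge N_0(K)$,*
$$C_P(\mu_{J,0})=\|C(J)\|+O_K(N^{-1/2}).$$

By Lemma 12 below, Theorems 6 and 8 also give Glauber dynamics a spectral gap $\Omega(1/n)$, and hence polynomial mixing from any start.

**Remark 9 (Scope).** All of these results need $N$ large, and they say nothing new for $N=1,2,3$. Some lower bound on $N$ is unavoidable: on $\mathbb Z^2$ the quantity $\chi_\infty$ is bounded at every temperature, yet the Ising model has a phase transition. Theorems 6 and 8 give a spectral gap, not a log-Sobolev inequality. We do not have a zero-field characterization for arbitrary $J$.

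### 1.2 Our techniques

**Challenge: the worst site.** At a typical configuration, the curvature of the model is close to a matrix $D-J$ with $D$ diagonal and deterministic. The fluctuation at each site has size $N^{-1/2}$. When $N$ is fixed and $n\to\infty$, however, some sites are always atypical, so no pointwise convexity argument applies.

**Absorbing the fluctuations.** Bochner's formula contains the nonnegative term $\mathbb E\|\nabla^2f\|_F^2$, which is usually discarded. We use it to pay for the fluctuations. For the gradient to concentrate where the curvature is atypical, it must vary quickly. The cost is paid site by site, so no factor of $n$ appears.

**A self-improving covariance bound.** Under all fields, the absorption needs a log-Sobolev inequality, and stochastic localization supplies one from any covariance bound. The inequality in turn shows that the covariance is within $O(N^{-1/2})$ of being dominated by a propagator. So a crude covariance bound implies a sharp one, and a continuity argument in the temperature closes the loop.

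**A vector field built from the propagator.** In zero field we cannot afford a supremum over tilts. Instead we integrate by parts against the vector field $C\,\mathrm{diag}(\delta)\,x$, where $\delta$ is the curvature fluctuation itself. This produces the Schur product of $C$ with the Gram matrix of the spins. That matrix is uniformly positive definite at *every* configuration.

### 1.3 Some example applications

**The lattice $\mathbb Z^d$.** On a torus, $C(J)=(m^2+\beta\mathsf L)^{-1}$, where $\mathsf L$ is the graph Laplacian and $m^2$ makes the diagonal equal to $1$. By the method of images, the diagonal is at least its infinite-volume value. Hence $m^2$ is bounded below, uniformly in the size, whenever $\beta<\beta_*(d)$.

Theorems 4 and 5 now give Theorem 1. Subsets of the torus are covered by Lemma 13(d), and boundary conditions are absorbed into $h$. For $d=3$ we have $\beta_*\approx0.2527$. The row-sum condition of [LL26] reaches $1/6$, and [AKV24] reaches about $0.098$.

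**The vector SK model.** For $\beta<1$ we have $S(1+\beta^2)=1$, and for $\beta>1$ we have $S(\lambda_+)=1/\beta$. So Corollary 7 gives Theorem 2. The mean-field condition stops at $\beta=1/2$, and [AKV24] at about $0.294$.

**Vector Hopfield networks.** Take $\tilde J=\frac\beta n\sum_{k\le\alpha n}\xi_k\xi_k^{\mathsf T}-\alpha\beta I$, with standard Gaussian patterns $\xi_k$. The Marchenko–Pastur law gives
$$S(\lambda_+)=\frac1{\beta(1+\sqrt\alpha)},\qquad S^{-1}(s)=\frac1s+\frac{\alpha\beta^2s}{1-\beta s}.$$
If $\beta(1+\sqrt\alpha)<1$, then $S^{-1}(1)<1+\sqrt\alpha/(1+\sqrt\alpha)<2$. So the threshold in Corollary 7 is exactly $\beta=1/(1+\sqrt\alpha)$. The mean-field condition stops at $1/(1+2\sqrt\alpha)$.

**The kagome antiferromagnet.** On a vertex-transitive torus the matrix $\Lambda=C(J)^{-1}+J$ is scalar. The top eigenvalue of $J$ has multiplicity at least $n/3$, and $\operatorname{tr}C(J)=n$, so $\|C(J)\|\le3$. Theorem 8 gives $C_P\le4$ at every inverse temperature $\beta$, once $N\ge N_0(\beta)$.

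### 1.4 Other related work

Dyson, Lieb and Simon [DLS78] bounded the $O(N)$ covariance when the spectrum of $J$ has width less than $1$. Bauerschmidt and Bodineau [BB19] proved a log-Sobolev inequality in the same range. Leake and Li [LL26] recently obtained optimal mixing when the absolute row sums are below $1$. The criterion of Helffer and Ledoux [Hel98, Led01] gives a spectral gap when $\lambda_{\max}(J)<1-O(1/N)$. For recent progress on spectral conditions for Ising spins, see [Wan26, BLO26, GSZ26].

The closest static result is due to Kupiainen [Kup80]. He proved a mass gap for the nearest-neighbor ferromagnet at large $N$, at all temperatures above the spherical critical one. See [DS26] for a recent continuum result at large $N$. Theorem 5 is an operator-norm analogue, for the spherical model, of the Ding–Song–Sun inequality [DSS23]. Site-dependent multipliers for disordered $J$ appear in physics in [BM82].

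Several of our ingredients are known. Lemma 12 follows [BB19, CE22, MS24]. Using an averaged curvature in place of the worst curvature is in the spirit of [CFG22]. The integration by parts in Lemma 14 is the classical Schwinger–Dyson equation, and the weights in Section 5.3 are those of the Combes–Thomas argument.

### 1.5 Organization

Section 2 collects preliminaries. Section 3 treats propagators and proves Theorem 5. Section 4 proves Theorem 4, and Section 5 proves the zero-field results.

## 2 Preliminaries

Configurations are $n\times N$ matrices, and $n\times n$ matrices act on the site index. We write $|\cdot|$ for the Euclidean norm, $t_-=\max(-t,0)$, and $\mathcal T_b\sigma\propto e^{\langle b,x\rangle}\sigma$.

### 2.1 Functional inequalities and mixing

The constant $C_P$ is the least one for which $\operatorname{Var}f\le C_P\,\mathbb E|\nabla f|^2$. We say that LSI holds with constant $L$ if $\operatorname{Ent}g^2\le2L\,\mathbb E|\nabla g|^2$; this implies $C_P\le L$. ATE with constant $L$ means
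$$\operatorname{Ent}f\le L\sum_i\mathbb E\operatorname{Ent}(f\mid x_{\sim i}),$$
and ATV is the same inequality for the variance. They make a Glauber step contract KL divergence and $\chi^2$ divergence, respectively, by the factor $1-1/(Ln)$.

This gives mixing from any start. Suppose $\|J\|\le K$. An update of site $i$ has density at most $e^{2KN\sqrt n}$ with respect to $\mathcal T_{h_i}\sigma$. Also $\mu_{J,h}\ge e^{-KNn}\bigotimes_i\mathcal T_{h_i}\sigma$. So, given an update schedule that has visited every site, the log-density of the chain with respect to $\mu_{J,h}$ is at most $3KNn^{3/2}$.

For a measure $e^{-V}$ with generator $\mathcal L=\Delta-\nabla V\cdot\nabla$, Bochner's formula [BGL14] reads
$$\mathbb E(\mathcal Lf)^2=\mathbb E\|\nabla^2f\|_F^2+\mathbb E\,(\mathrm{Ric}+\nabla^2V)(\nabla f,\nabla f).\tag{1}$$
We use two standard consequences.

- If $\mathbb E(\mathcal Lf)^2\ge\gamma\,\mathbb E|\nabla f|^2$ for all $f$, then $C_P\le1/\gamma$.
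- In Euclidean space, if $\mathbb E(\mathcal Lf)^2\ge\mathbb E\langle\nabla f,T\nabla f\rangle$ for a fixed $T\succ0$ and all $f\in C_c^\infty$, then $\operatorname{cov}\preceq T^{-1}$.

For the second, note that $\operatorname{Cov}(\langle u,z\rangle,-\mathcal Lf)=\mathbb E\langle u,\nabla f\rangle\le\langle u,T^{-1}u\rangle^{1/2}\|\mathcal Lf\|_2$. The functions $\mathcal Lf$ are dense among mean-zero functions [CFM04].

We also use Kato's inequalities on a product space:
$$\sum_i\big|\nabla|\nabla_if|\big|^2\le\|\nabla^2f\|_F^2,\qquad\big|\nabla|\nabla f|\big|\le\|\nabla^2f\|_F.\tag{2}$$

### 2.2 A single spin

Let $N\ge2$ and $F(z)=\log\int e^{\langle z,x\rangle}\sigma(dx)$. Since $F$ is radial, we can write $\nabla F(z)=w(z)z$ with $w$ radial.

**Lemma 10.** *We have $0<w\le1$, and $w(z)\to0$ as $|z|\to\infty$. The matrix $\nabla^2F(z)=\operatorname{cov}(\mathcal T_z\sigma)$ has eigenvalue $w(z)$ on $z^\perp$, and its remaining eigenvalue lies in $[0,w(z)]$. The function $w$ is $4/\sqrt N$-Lipschitz.*

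*Proof.* By [DLS78, Theorem D.2], $|\nabla F|$ is a concave function of $|z|$, with value $0$ and slope $1$ at the origin. Together with $|\nabla F|\le\sqrt N$, this gives all claims but the last.

Let $z=re_1$, and let $s$ be the first coordinate of $x\sim\mathcal T_z\sigma$. Then $w=\mathbb E(N-s^2)/(N-1)$, so $|\partial_rw|=|\operatorname{Cov}(s,s^2)|/(N-1)$. The map $s\mapsto s^2$ is $2\sqrt N$-Lipschitz on the support, and $\operatorname{Var}s\le1$. Hence $|\partial_rw|\le2\sqrt N/(N-1)$. ∎

**Lemma 11.** *Let $x\sim\mathcal T_b\sigma$ and $t=\langle b,x\rangle$. For every Lipschitz $g$,*
$$\mathbb E[t_-g^2]\le2\,\mathbb E|\nabla g|^2+\mathbb Eg^2.$$
*Consequently $C_P(\mathcal T_b\sigma)\le2$ for $N\ge6$.*

*Proof.* Let $\theta=1/(1+e^t)$ and $X=\theta\nabla t$. We have $\theta+\theta'=\theta^2$ and $\Delta t=-\frac{N-1}Nt$. So the divergence of $X$ with respect to $\mathcal T_b\sigma$ is $|X|^2-\frac{N-1}Nt\theta$. Integrating by parts,
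$$\mathbb E\big[g^2\big(|X|^2-\tfrac{N-1}Nt\theta\big)\big]=-2\,\mathbb E[g\langle\nabla g,X\rangle]\le\mathbb E|\nabla g|^2+\mathbb E[g^2|X|^2].$$
Since $-t\theta\ge t_--1$, the first claim follows.

The curvature in (1) is $(N-2+t)/N$. Taking $g=|\nabla f|$ and using (2) gives $\mathbb E(\mathcal Lf)^2\ge(1-3/N)\,\mathbb E|\nabla f|^2$. ∎

### 2.3 The Hubbard–Stratonovich transform

Let $\|J\|\le K$ with $K\ge1$. Put $M=J+(K+1)I$, so that $I\preceq M\preceq3KI$. For $x\sim\mu=\mu_{J,h}$ and an independent standard Gaussian $\xi$, let $\pi$ be the law of
$$z=h+Mx+M^{1/2}\xi .$$
By Bayes' rule, $x$ given $z$ has law $\bigotimes_i\mathcal T_{z_i}\sigma$. Moreover $\pi\propto e^{-V}$ with
$$V(z)=\tfrac12\langle z-h,M^{-1}(z-h)\rangle-\sum_iF(z_i).$$

**Lemma 12.**

- *(a) If $\chi_N(sJ)\le\chi$ for all $s\in[0,1]$, then $\pi$ satisfies LSI with constant $3Ke^{6K\chi}$.*
- *(b) If $\pi$ satisfies LSI with constant $L$, then $\mu$ satisfies ATE with constant $1+L$. If $C_P(\pi)\le L$, then $\mu$ satisfies ATV with constant $1+L$.*
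- *(c) $C_P(\pi)\le9K^2C_P(\mu)+3K$. For $N\ge6$, ATV with constant $L$ implies $C_P(\mu)\le2L$.*

*Proof.* (a) Consider the stochastic localization $y_s=sM^{1/2}x+B_s$, where $B$ is a Brownian motion. Then $h+M^{1/2}y_1\sim\pi$. Given the path up to time $s$, the law of $x$ is $\mu_{(1-s)J,\,h+M^{1/2}y_s}$.

Hence $y$ solves a stochastic differential equation with unit noise and drift $M^{1/2}\mathbb E[x\mid y_s]$. This drift is $3K\chi$-Lipschitz. By Grönwall's inequality, $y_1$ is an $e^{3K\chi}$-Lipschitz function of the driving noise in the Cameron–Martin norm. The Gaussian LSI now gives (a).

(b) Let $\bar f(z)=\mathbb E[f\mid z]$, so that $\nabla\bar f=\operatorname{Cov}(f,x\mid z)$. All tilts of the conditional law have covariance at most $I$. The entropy inequality therefore gives $|\nabla\bar f|^2\le2\bar f\operatorname{Ent}(f\mid z)$. By LSI, $\operatorname{Ent}_\pi\bar f\le L\,\mathbb E\operatorname{Ent}(f\mid z)$. Thus
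$$\operatorname{Ent}_\mu f\le(1+L)\,\mathbb E\operatorname{Ent}(f\mid z)\le(1+L)\sum_i\mathbb E\operatorname{Ent}(f\mid z,x_{\sim i})\le(1+L)\sum_i\mathbb E\operatorname{Ent}(f\mid x_{\sim i}).$$
The variance case is the same, using $|\nabla\bar f|^2\le\operatorname{Var}(f\mid z)$.

(c) The first claim is tensorization of the Poincaré inequality for $(x,\xi)$. The second follows from Lemma 11. ∎

## 3 Propagators of the spherical model

**Lemma 13.**

- *(a) Two propagators satisfy $\operatorname{tr}[(G^{-1}-G'^{-1})(G-G')]\le0$, with equality only if $G=G'$. In particular, a propagator is determined by its diagonal.*
- *(b) The function $s\mapsto s\chi_\infty(sJ)$ is nondecreasing. A propagator with diagonal at most $r$ has norm at most $r\chi_\infty(rJ)$.*
- *(c) If $\lambda_{\max}(J)<1$, then $\chi_\infty(J)\le1/(1-\lambda_{\max}(J))$.*
- *(d) Passing to a principal submatrix of $J$ does not increase $\chi_\infty$.*

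*Proof.* (a) The trace equals $\sum_k(2-\nu_k-\nu_k^{-1})$, where $\nu_k>0$ are the eigenvalues of $G^{-1}G'$. If the diagonals agree, the trace vanishes because $G^{-1}-G'^{-1}$ is diagonal.

(b) If $G$ is a propagator for $J$, then $G/r$ is one for $rJ$. Both claims follow.

(c) Since $G_{ii}\ge1/D_i$, the condition $G_{ii}\le1$ forces $D\succeq I$.

(d) Increase $D$ slightly on the retained sites, and let it tend to infinity on the others. ∎

We will also use the identity
$$D_iG_{ii}=1+(JG)_{ii}.\tag{3}$$

*Proof of Theorem 5.* We may assume that $J$ is irreducible. Let $C=C(J)$, and let $G=(D-J)^{-1}$ be a propagator with $G_{jj}\le1$ for all $j$. Let $\lambda_0$ and $\lambda$ be the least eigenvalues of $C^{-1}$ and $G^{-1}$. By Perron–Frobenius, their eigenvectors $\phi$ and $\psi$ can be taken positive. Scale them so that $\psi\le\phi$, with equality at some site $i$.

For any $f\in\mathbb R^n$, with products taken entrywise,
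$$\langle\psi f,G^{-1}\psi f\rangle=\tfrac12\sum_{j,k}J_{jk}\psi_j\psi_k(f_j-f_k)^2+\lambda\sum_j\psi_j^2f_j^2 .$$
The same identity holds for $(\phi,C,\lambda_0)$.

Suppose $\lambda<\lambda_0$. Then the form for $\psi$ is strictly smaller than the form for $\phi$ at every $f\ne0$. Minimizing both over $f$ with $f_i=1/\psi_i=1/\phi_i$ gives $1/G_{ii}<1/C_{ii}=1$, a contradiction. Hence $\|G\|\le\|C\|$. ∎

## 4 Rapid mixing under all external fields

We keep the notation of Section 2.3. Define
$$\Gamma_{ij}=\tfrac1N\,\mathbb E\langle x_i-\mathbb Ex_i,\,x_j-\mathbb Ex_j\rangle,\qquad\bar w_i=\mathbb E\,w(z_i),\qquad D_i=\bar w_i^{-1}-(K+1).$$
Note that $\Gamma_{ii}=1-|\mathbb Ex_i|^2/N$ and $\|\Gamma\|\le\|\operatorname{cov}(\mu)\|$. The theorem rests on two lemmas, which are proved in Section 4.2.

**Lemma 14.** *Suppose $C_P(\pi)\le L$, where $L\ge1$ and $\tau:=L^{5/2}/\sqrt N\le1/16$. Then $G=(D-J)^{-1}$ is a propagator, and $\|G-\Gamma\|\le10\tau$.*

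**Lemma 15.** *If in addition $\pi$ satisfies LSI with constant $L$, then $\operatorname{cov}(\mu)\preceq(\Gamma+18\tau I)\otimes I_N$.*

### 4.1 Proof of Theorem 4

Let $L=3Ke^{48K^3}$, and choose $N_0$ so that $28\tau\le\varepsilon$.

**Upper bound and ATE.** We first note that
$$\chi_\infty(sJ)\le4K^2\qquad(0\le s\le1+\varepsilon).$$
This follows from Lemma 13(c) when $s\le1/(2K)$, and from Lemma 13(b) otherwise.

Fix $t\le1$, and suppose that $\chi_N(sJ)\le8K^2$ for all $s\le t$. Apply Lemma 12(a) to $tJ$. For every $h$, the transform of $\mu_{tJ,h}$ then satisfies LSI with constant $L$. Lemmas 14 and 15 give a propagator $G$ for $tJ$ with
$$G_{ii}\le1+10\tau,\qquad\|\operatorname{cov}(\mu_{tJ,h})\|\le\|G\|+28\tau.$$
By Lemma 13(b),
$$\chi_N(tJ)\le(1+\varepsilon)\chi_\infty((1+\varepsilon)tJ)+\varepsilon<6K^2.\tag{4}$$

For fixed $n$ and $N$, the spins are bounded. So $\operatorname{cov}(\mu_{tJ,h})$ is Lipschitz in $t$, uniformly in $h$, and $t\mapsto\chi_N(tJ)$ is continuous. It starts at $\chi_N(0)=1$, and by (4) it cannot reach $8K^2$.

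Thus (4) holds at $t=1$, and $\pi$ satisfies LSI with constant $L$ for every $h$. Lemma 12(b) gives ATE.

**Lower bound and converse.** In case 1 we have just shown that $C_P(\pi)\le L$ for all $h$. In case 2 the same bound follows from Lemma 12(c). So Lemma 14 assigns to each $h$ a propagator $G(h)$, continuous in $h$, with $\|G(h)\|\le\chi_N(J)+10\tau$.

We claim that every propagator $G^*$ for $J$ with diagonal at most $1-\varepsilon$ equals some $G(h)$.

The map $h\mapsto\mathbb Ex$ of this exponential family is a homeomorphism onto the product of open balls of radius $\sqrt N$. For $s\in[0,1)^n$, let $h(s)$ be the field with $\mathbb Ex_i=s_i\sqrt Ne_1$ for all $i$. Consider the faces of the cube.

- If $s_i=0$, then $G(h(s))_{ii}\ge1-10\tau\ge G^*_{ii}$.
- If $s_i\to1$, then $|h_i(s)|\to\infty$, because the field that the other spins exert on site $i$ is bounded. Then $\bar w_i\to0$ and $D_i\to\infty$. By (3), $G(h(s))_{ii}\to0$. All these limits are uniform in the other coordinates of $s$.

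By the Poincaré–Miranda theorem on a cube $[0,s_*]^n$ with $s_*$ close to $1$, some $G(h(s))$ has the same diagonal as $G^*$. Lemma 13(a) proves the claim.

Now let $G_0$ be a propagator for $(1-\varepsilon)J$ with diagonal at most $1$. Applying the claim to $G^*=(1-\varepsilon)G_0$ yields
$$(1-\varepsilon)\chi_\infty((1-\varepsilon)J)\le\chi_N(J)+\varepsilon .$$
This is the lower bound in case 1. In case 2 we have $\chi_N(J)\le K$, which gives $\chi_\infty((1-\varepsilon)J)\le2K$. ∎

### 4.2 Comparing the covariance with a propagator

Write $w_i=w(z_i)$, $W=\operatorname{diag}(w_i)$, $\bar W=\mathbb EW$ and $B=M^{-1}-\bar W$. Let $\tilde z=z-\mathbb Ez$, and set
$$\Sigma=\tfrac1N\,\mathbb E[\tilde z\tilde z^{\mathsf T}]=M+M\Gamma M.$$
The Poincaré inequality gives $0\prec\Sigma\preceq LI$ and $\operatorname{Var}w_i\le16L/N$.

*Proof of Lemma 14.* We have $\nabla V=Bz-M^{-1}h-(W-\bar W)z$. Integration by parts gives $\frac1N\mathbb E[\nabla V\,\tilde z^{\mathsf T}]=I$, that is,
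$$B\Sigma=I+R,\qquad R=\tfrac1N\,\mathbb E[(W-\bar W)z\,\tilde z^{\mathsf T}].$$

To bound $R$, fix unit vectors $a,u\in\mathbb R^n$ and put
$$Y=\sum_ia_i(w_i-\bar w_i)z_i,\qquad Z=\sum_ju_j\tilde z_j.$$
Then $a^{\mathsf T}Ru=\frac1N\mathbb E\langle Y-\mathbb EY,Z\rangle$ and $\mathbb E|Z|^2\le NL$.

The Jacobian of $Y$ in $z_i$ is $a_i(\nabla^2F(z_i)-\bar w_iI)$. By Lemma 10, its squared Frobenius norm is at most $a_i^2(N(w_i-\bar w_i)^2+1)$. The Poincaré inequality, applied to each coordinate of $Y$, gives
$$\mathbb E|Y-\mathbb EY|^2\le L(16L+1)\le 17L^2.$$
Hence $\|R\|\le5L^{3/2}/\sqrt N=5\tau/L<1/2$.

If $Bv=bv$ with $|v|=1$, then $b\,v^{\mathsf T}\Sigma v=1+v^{\mathsf T}Rv>0$. So $B\succ0$. Since $B^{-1}=\Sigma(I+R)^{-1}$,
$$\|B^{-1}-\Sigma\|\le10\tau,\qquad\|B^{-1}\|\le2L.\tag{5}$$

Finally, $B\succ0$ is equivalent to $D-J=\bar W^{-1}-M\succ0$. The Woodbury identity gives $B^{-1}=M+MGM$. Thus $\|M(G-\Gamma)M\|\le10\tau$, and the lemma follows because $M\succeq I$. ∎

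*Proof of Lemma 15.* By Lemma 10 and Herbst's argument, $\log\mathbb Ee^{s(w_i-\bar w_i)}\le8s^2L/N$. The entropy inequality and LSI then give, for Lipschitz $g$ and $s>0$,
$$s\,\mathbb E[(w_i-\bar w_i)g^2]\le2L\,\mathbb E|\nabla g|^2+\frac{8s^2L}N\,\mathbb Eg^2 .$$
Take $s=2L$ and $g=|\nabla_if|$, and sum over $i$. By (2),
$$\sum_i\mathbb E\big[(w_i-\bar w_i)|\nabla_if|^2\big]\le\mathbb E\|\nabla^2f\|_F^2+\theta\,\mathbb E|\nabla f|^2,\qquad\theta=\frac{16L^2}N .$$

Lemma 10 gives $\nabla^2V\succeq(M^{-1}-W)\otimes I_N$. So (1) yields
$$\mathbb E(\mathcal Lf)^2\ge\mathbb E\langle\nabla f,(B-\theta I)\nabla f\rangle .$$
Since $\theta\le1/(4L)$, the bounds (5) imply $B-\theta I\succeq B/2$ and
$$(B-\theta I)^{-1}\preceq B^{-1}+8\theta L^2I\preceq\Sigma+18\tau I.$$
Therefore $\operatorname{cov}(\pi)\preceq(\Sigma+18\tau I)\otimes I_N$. The lemma follows from $\operatorname{cov}(\pi)=M+M\operatorname{cov}(\mu)M$ and $M\succeq I$. ∎

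## 5 Spectral gap in zero field

Let $\mu=\mu_{J,0}$, and fix a propagator $C=A^{-1}$ with $A=\Lambda-J$. Then $\mu\propto e^{-\langle x,Ax\rangle/2}$ on the product of spheres. Put
$$b=Jx,\qquad t_i=\langle x_i,b_i\rangle,\qquad\delta_i=\frac{N-1+t_i}N-\Lambda_i,\qquad Q=\frac{xx^{\mathsf T}}N .$$
We also write $\delta$ for the diagonal matrix with entries $\delta_i$. The sphere has Ricci curvature $(N-2)/N$, so (1) becomes
$$\mathbb E(\mathcal Lf)^2=\mathbb E\|\nabla^2f\|_F^2+\mathbb E\big\langle\nabla f,\big(A+\delta-\tfrac1NI\big)\nabla f\big\rangle.\tag{6}$$

Let $P_k=I-x_kx_k^{\mathsf T}/N$. For a smooth ambient vector field $u$, the divergence of its tangent part $Pu$ with respect to $\mu$ is
$$\operatorname{div}_\mu(Pu)=\sum_k\operatorname{tr}(P_k\partial_ku_k)-\langle Ax,u\rangle-\sum_k\delta_k\langle x_k,u_k\rangle.\tag{7}$$
Indeed, the unweighted divergence is $\sum_k[\operatorname{tr}(P_k\partial_ku_k)-\frac{N-1}N\langle x_k,u_k\rangle]$. From it we subtract $\langle Ax,Pu\rangle$, using $\langle x_k,(Ax)_k\rangle=N\Lambda_k-t_k$.

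### 5.1 Controlling the curvature fluctuations

**Lemma 16.** *Let $\|J\|,\|C\|\le K$. Let $\rho\in(0,1]^n$ and $E=\operatorname{diag}(\sqrt{\rho_j})$. Suppose that $v^{\mathsf T}E^{-1}CEv\ge c|v|^2$ for all $v$, where $c>0$. Then for every Lipschitz $g$,*
$$\mathbb E\Big[g^2\sum_j\rho_j\delta_j^2\Big]\le O_{K,c}(1)\Big(\frac1N\,\mathbb E|\nabla g|^2+\sum_j\rho_j\Big((C_{jj}-1)^2+\frac1N\Big)\,\mathbb Eg^2\Big).$$

*Proof.* Apply (7) to
$$u_k=\sum_jC_{kj}\rho_j\delta_jx_j,$$
and write $d_j=\sqrt{\rho_j}\,\delta_j$. We evaluate the three terms.

For the first, the derivative of $\delta_j$ in $x_k$ is $(\mathbf 1_{j=k}b_j+J_{jk}x_j)/N$, and $P_kx_k=0$. So
$$\sum_k\operatorname{tr}(P_k\partial_ku_k)=(N-1)\sum_kC_{kk}\rho_k\delta_k+\sum_{j,k}\rho_jC_{kj}J_{jk}(1-Q_{jk}^2).$$
By Cauchy–Schwarz in $k$, the last sum is at most $K^2\sum_j\rho_j$ in absolute value.

For the second, $AC=I$ gives $\langle Ax,u\rangle=N\sum_j\rho_j\delta_j$.

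For the third, let $v^\alpha\in\mathbb R^n$ have entries $d_jx_{j\alpha}$, for $\alpha\le N$. Then at every configuration,
$$\sum_k\delta_k\langle x_k,u_k\rangle=\sum_\alpha(v^\alpha)^{\mathsf T}E^{-1}CE\,v^\alpha\ge cN|d|^2 .$$

Put $e_j=\sqrt{\rho_j}\,((1-1/N)C_{jj}-1)$. We have shown that
$$cN|d|^2\le-\operatorname{div}_\mu(Pu)+N|e||d|+K^2\sum_j\rho_j.$$
Multiply by $g^2$ and integrate by parts. Since $|u|\le K\sqrt N|d|$, the quantity $X=\mathbb E[g^2|d|^2]$ satisfies
$$cX\le\Big(\frac{2K}{\sqrt N}\|\nabla g\|_2+|e|\,\|g\|_2\Big)\sqrt X+\frac{K^2}N\sum_j\rho_j\,\|g\|_2^2 .$$
Solving for $X$ proves the lemma. ∎

### 5.2 Mean-field interactions

*Proof of Theorem 6.* Note that
$$\Lambda_i+\delta_i-\frac1N=\frac{N-2+t_i}N\ge\max(\Lambda_i+\delta_i,1)-\frac{2+(t_i)_-}N.$$
Apply Lemma 11 to the spin $x_i$, conditionally on the others, with $g=|\nabla_if|$. Summing over $i$ and using (2) and (6),
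$$\mathbb E(\mathcal Lf)^2\ge\Big(1-\frac2N\Big)\mathbb E\|\nabla^2f\|_F^2+\mathbb E\big\langle\nabla f,(\max(\Lambda+\delta,I)-J)\nabla f\big\rangle-\frac3N\,\mathbb E|\nabla f|^2 .$$

The middle matrix is at least $\varepsilon I$ when $\sum_j\delta_j^2\le\varepsilon n$, and it is always at least $-KI$. Hence at every configuration,
$$\max(\Lambda+\delta,I)-J\succeq\Big(\varepsilon-\frac{K+1}{\varepsilon n}\sum_j\delta_j^2\Big)I.$$

Lemma 16, with $\rho\equiv1$, $c=1/K$ and $g=|\nabla f|$, gives
$$\frac1n\,\mathbb E\Big[|\nabla f|^2\sum_j\delta_j^2\Big]\le O_K(1)\Big(\frac1N\,\mathbb E\|\nabla^2f\|_F^2+\Big(\eta+\frac1N\Big)\mathbb E|\nabla f|^2\Big).$$
For $\eta$ small and $N$ large, depending only on $K$ and $\varepsilon$, we conclude that $\mathbb E(\mathcal Lf)^2\ge\frac\varepsilon2\,\mathbb E|\nabla f|^2$. ∎

*Proof of Corollary 7.* We use concentration on the sphere. If $T$ is a bounded function of $\tilde J$ and $u$ is a fixed unit vector, then
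$$\mathbb P\big(|u^{\mathsf T}Tu-\tfrac1n\operatorname{tr}T|>\kappa\big)\le2e^{-\Omega(\kappa^2n)}.$$
In particular, all diagonal entries of $T$ equal $\frac1n\operatorname{tr}T+o(1)$. All estimates below hold with high probability.

**Part 1.** Take $\Lambda=\lambda I-\operatorname{diag}(\tilde J)$, so that $C=(\lambda I-\tilde J)^{-1}$. Then $\Lambda_i=\lambda+o(1)$ and $C_{ii}=1+o(1)$ uniformly in $i$. This is hypothesis 1 of Theorem 6. Jensen's inequality gives $\lambda\ge1$.

Fix $\kappa>0$ with $(\lambda-1)(1+\kappa)<1$. A union bound over supports, with a net on each, shows that for small $\varepsilon$,
$$\|C_{UU}\|\le1+\kappa\qquad\text{whenever }|U|\le\varepsilon^{1/3}n.$$
Equivalently, the coordinate projection $\Pi_U$ satisfies $\Pi_U\preceq(1+\kappa)C^{-1}$.

Suppose $\sum_i\Delta_i^2\le\varepsilon n$. The set $U=\{i:\Delta_i<-\varepsilon^{1/3}\}$ has at most $\varepsilon^{1/3}n$ elements. Therefore
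$$\max(\Lambda+\Delta,I)-J\succeq C^{-1}-(\lambda-1+o(1))\Pi_U-\varepsilon^{1/3}I\succeq\varepsilon I,$$
provided $\varepsilon$ is small enough. This is hypothesis 2.

**Part 2.** Suppose $C_P(\mu_{J,0})\le K$, where without loss of generality $K\geq1$ and $\|J\|\le K$. In zero field $\Gamma_{ii}=1$. Lemmas 12(c) and 14 give a diagonal $\tilde D$ such that $G=(\tilde D-\tilde J)^{-1}\succ0$ satisfies
$$\|G\|\le2K,\qquad G_{ii}=1+O_K(N^{-1/2}).$$
By (3), $\|\tilde D\|=O_K(1)$. Let $\bar D=\frac1n\operatorname{tr}\tilde D$.

Let $\Pi$ project onto the eigenvalues of $\tilde J$ above $\lambda_+-1/(16K)$. It has rank $\Omega(n)$ and asymptotically constant diagonal. Taking the trace of $\tilde D-\tilde J\succeq I/(2K)$ against $\Pi$ gives
$$\bar D\ge\lambda_++\frac7{16K}-o(1).$$

Now put $\lambda=\lambda_++1/(4K)$ and $G'=(\lambda I-\tilde J)^{-1}$. Lemma 13(a) says that $\sum_i(\tilde D_i-\lambda)(G_{ii}-G'_{ii})\le0$. Since $G'_{ii}=S(\lambda)+o(1)$, this gives
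$$(1-S(\lambda))(\bar D-\lambda)\le O_K(N^{-1/2})+o(1).$$
The left side is at least $3(1-S(\lambda_+))/(16K)-o(1)$, which is a contradiction for large $N$. ∎

### 5.3 Finite-range interactions

*Proof of Theorem 8.* Take $C=C(J)$. All implied constants depend only on $K$. By (3), $\|A\|\le3K^2$, so $C\succeq I/(3K^2)$.

**Upper bound.** Fix a site $i$, and let $\rho_j=e^{-2\gamma\operatorname{dist}(i,j)}$. Since $J$ has range $1$ and bounded row sums, $\|E^{-1}AE-A\|=O(\gamma)$. Hence $\|E^{-1}CE-C\|=O(\gamma)$ for small $\gamma$. So for a suitable $\gamma=\gamma(K)$, Lemma 16 applies with $c=1/(6K^2)$.

Polynomial growth gives $\sum_j\rho_j=O(1)$, and so
$$\mathbb E[\delta_i^2g^2]\le O(1/N)\big(\mathbb E|\nabla g|^2+\mathbb Eg^2\big).\tag{8}$$
Because $2|\delta_i|\le\sqrt N\delta_i^2+1/\sqrt N$, it follows that
$$\mathbb E[|\delta_i|g^2]\le O(N^{-1/2})\big(\mathbb E|\nabla g|^2+\mathbb Eg^2\big).$$
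Take $g=|\nabla_if|$, sum over $i$, and use (2) and (6). For large $N$,
$$\mathbb E(\mathcal Lf)^2\ge\big(\|C\|^{-1}-O(N^{-1/2})\big)\,\mathbb E|\nabla f|^2 .$$
This proves $C_P\le\|C\|+O(N^{-1/2})$.

**Lower bound.** Let $a$ be a unit top eigenvector of $C$, and put
$$Z=\sum_ja_jx_j,\qquad Y=\sum_ja_j\delta_jx_j.$$
Both have mean zero, by the symmetry $x\mapsto-x$. Taking expectations in (7) with $u=aa^{\mathsf T}x$ gives
$$\|C\|^{-1}\,\mathbb E|Z|^2=N-1-\mathbb E\langle Y,Z\rangle .$$

Each $\delta_j$ depends on $O(1)$ spins, and $|\nabla\delta_j|=O(N^{-1/2})$. Also $\mathbb E\delta_j^2=O(1/N)$, by (8) with $g=1$. So $\mathbb E\|\nabla Y\|_F^2=O(1)$.

The Poincaré inequality just proved gives $\mathbb E|Y|^2=O(1)$ and $\mathbb E|Z|^2\le NC_P=O(N)$. Hence $\mathbb E\langle Y,Z\rangle=O(\sqrt N)$, and
$$C_P\ge\tfrac1N\,\mathbb E|Z|^2\ge\|C\|-O(N^{-1/2}).\qquad∎$$
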